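\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\O{\mathcal O}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cY{\mathcal Y}
\def\Mb{\overline{M}_g}
\def\Ms{\overline{\mathcal M}_g}
\def\Mo{M_g^{\circ}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\covgen}{cov.gen}
\DeclareMathOperator{\conngen}{conn.gen}

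\begin{document}
\title[The covering genus of the moduli space of curves]{A quadratic bound for the covering genus of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a curve through a very general point of the moduli space $\Mb$ has geometric genus at least $cg^2$, where $g\ge 24$ and $c>0$ is an absolute constant. The previous lower bound, due to Farkas, is linear in $g$. The proof constructs a nef class on the square of such a curve from its deformations and from the quadrics containing bicanonical curves. Combining this class with the growth of Weil--Petersson volumes, we also prove that a curve through two very general points of $\Mb$ has geometric genus at least $cg^{7/3}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Mb$ be the coarse moduli space of complex stable curves of genus $g$. Its birational type for large $g$ was determined in the 1980s by Harris, Mumford and Eisenbud \cite{HM}, \cite{EH}:

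\begin{theorem}[Harris--Mumford--Eisenbud]\label{HME}
The variety $\Mb$ is of general type for $g\ge 24$. In particular, it contains no rational curve through a general point.
\end{theorem}

The \emph{covering genus} $\covgen(\Mb)$ is the least geometric genus of a curve through a very general point of $\Mb$. To make Theorem~\ref{HME} quantitative, one asks how fast this number grows with $g$. A logarithmic lower bound was proposed by Farkas in 2006 (\cite{Far1} Question~4.4), and the question is an instance of Donagi's problem on measures of irrationality of moduli spaces (\cite{BDELU} Problem~4.4). Recently Farkas \cite{Far2} obtained the linear bounds
\[
\covgen(\Mb)\ge \frac{3g+439}{443}\quad (g\ge 140),\qquad \liminf_{g\to\infty}\frac{\covgen(\Mb)}{g}\ge 1.
\]
Our main result shows that the true growth is not linear.

\begin{theorem}[Covering genus]\label{Introcov}
There is an absolute constant $c>0$ such that
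\[
\covgen(\Mb)\ge cg^2\quad\text{for all } g\ge 24.
\]
\end{theorem}

Thus, if a non-isotrivial fibered surface has a very general curve of genus $g\ge24$ as a fiber, then its base has genus at least $cg^2$, whatever the singular fibers are.

\subsection{Nefness theorem}
The linear bound in \cite{Far2} comes from a count of parameters. A covering family of curves depends on at least $3g-4$ parameters, and by Arakelov--Parshin rigidity these must be moduli of the curve together with its set of degenerate fibers. We use the parameters in a different way, namely to bound the ramification of all correspondences on the curve.

For a smooth projective curve $B$, let $F_1$, $F_2$ and $\Delta$ be the numerical classes of the two fibers and of the diagonal in $B\times B$. The following is a short form of Theorem~\ref{nef}.

\begin{theorem}[Nefness theorem]\label{Intronef}
There is an absolute constant $C$ with the following property. Let $g>200$, and let $B$ be a general member of a covering family of curves of genus $h$ on $\Mb$. Then $h\ge2$ and
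\[
\Bigl(1+\frac{Ch}{g}\Bigr)(F_1+F_2)-\Delta
\]
is nef on $B\times B$.
\end{theorem}

The self-intersection number of this class is $2(Ch/g)^2-2h$, so Theorem~\ref{Introcov} follows. This last step is the usual constraint on the nef cone of the square of a curve (cf.\ \cite{Kou} and Section~1.5.B of \cite{Laz}).

The idea of the proof is as follows. The deformations of $B$ trivialize its conormal bundle generically. Hence they place the projected bicanonical models of almost all the curves parametrized by $B$ in one projective space. Two distinct models impose about $9g$ conditions on quadrics, whereas one model imposes only $7g-7$. Along a correspondence on $B$, the restriction map of quadrics therefore drops rank by an amount of order $g$ at every point of the diagonal. We bound the total drop of rank by a computation of degrees.

\subsection{Connecting genus}
Let $\conngen(\Mb)$ be the least geometric genus of an irreducible curve through a very general pair of points of $\Mb$. As a second application of Theorem~\ref{Intronef}, we prove the following (the version including the degree of the Hodge class is Theorem~\ref{conn}).

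\begin{theorem}[Connecting genus]\label{Introconn}
There is an absolute constant $c>0$ such that
\[
\conngen(\Mb)\ge cg^{7/3}\quad\text{for all } g\ge 24.
\]
\end{theorem}

Connecting genera of arbitrary varieties were studied by Chen, Lazarsfeld and Moretti \cite{CLM}, whose theorem gives $\conngen(\Mb)>3g-3$ for $g\ge24$. The additional ingredient in Theorem~\ref{Introconn} is a divisor on $\Mb\times\Mb$ which is very singular along the diagonal. It is found by counting sections, using the large size of the Weil--Petersson volume. These volumes were used to produce effective divisors on $\Mb$ itself by Bakker and Grushevsky \cite{BG}. We do not know whether the exponents $2$ and $7/3$ are optimal.

\subsection{Structure of the paper}
Section~2 lists conventions and the standard facts that we use. In Section~3, we attach vector bundles to a curve in $\Mb$ and estimate their degrees when the curve moves in a covering family. Section~4 contains the proofs of Theorems~\ref{Intronef} and \ref{Introcov}, and Section~5 that of Theorem~\ref{Introconn}. Two auxiliary results on a fixed curve are postponed to the appendices. Appendix~A treats the action of an automorphism on quadratic differentials, and Appendix~B gives a Castelnuovo-type bound for a union of two curves.

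\section{Notations}

\begin{itemize}
\item
The base field is $\C$. We assume $g\ge4$ and put $n:=3g-3$.

\item
We write $\Ms$ for the moduli stack of stable curves. The open set $\Mo\subset\Mb$ parametrizes smooth curves without non-trivial automorphisms. It is smooth and carries a universal family.

\item
We write $\lambda$ for the Hodge class and $\delta=\sum_i\delta_i$ for the boundary class, and put $\kappa:=12\lambda-\delta$. They are also regarded as $\Q$-Cartier classes on $\Mb$. The class $\lambda$ is semiample, and $\kappa$ is ample \cite{CH}.

\item
We put $\cA:=\Omega_{\Ms}(\log\delta)$. This vector bundle is the direct image of the square of the relative dualizing sheaf of the universal curve.

\item
Let $f\colon X\to D$ be a family of stable curves of genus $g$ over a smooth projective curve, with smooth general fiber. Then $\omega_f$ is nef \cite{Ara} and $(\omega_f)^2=\deg_D\kappa$. For $j\ge2$, the bundle $f_*\omega_f^{\otimes j}$ commutes with base change and is nef \cite{Kol}. It has rank $(2j-1)(g-1)$ and degree $\deg_D\bigl(\lambda+\binom j2\kappa\bigr)$ \cite{Mum}.

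\item
A \emph{family of curves on $\Mb$} consists of a smooth projective morphism $\cB\to T$ with connected $1$-dimensional fibers over a smooth variety, and a morphism $\psi\colon\cB\to\Mb$ which maps a general fiber birationally onto its image. It is \emph{covering} if $\psi$ is dominant, and \emph{connecting} if $\cB\times_T\cB\to\Mb\times\Mb$ is dominant. By the countability of the components of the Hilbert scheme, $\covgen(\Mb)$ (resp.\ $\conngen(\Mb)$) is the least genus of the fibers of a covering (resp.\ connecting) family.

\item
For a vector bundle $E$ on a smooth projective curve, $\mu_{\max}(E)$ and $\mu_{\min}(E)$ are the largest and the smallest Harder--Narasimhan slopes. Passing from $E$ to $\Sym^jE$ multiplies both by $j$. We have $h^0(E)=0$ if $\mu_{\max}(E)<0$, and $h^0(E)\le\rank(E)(\mu_{\max}(E)+1)$ otherwise.

\item
Let $\varphi$ be an automorphism of a stable curve $C$. Write the eigenvalues of $\varphi^*$ on $H^0(C,\omega_C^{\otimes2})$ as $\exp(2\pi\sqrt{-1}\,x_j)$ with $0\le x_j<1$. We put
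\[
\age(\varphi):=\sum_jx_j,\qquad r(\varphi):=\#\{j\mid x_j\ne0\}.
\]
\end{itemize}

\section{Covering families of curves}

We first introduce the objects attached to a curve in the coarse moduli space.

\begin{definition}
Let $\psi\colon B\to\Mb$ be a non-constant morphism from a smooth projective curve whose image meets $\Mo$. A \emph{stable model} of $\psi$ consists of a connected Galois cover $\rho\colon B'\to B$, with group $G$, and a family of stable curves $f\colon X\to B'$ extending the pull-back of the universal family on $\Mo$. It exists by stable reduction, and $G$ acts on $X$ by the uniqueness of stable extensions. For $j\ge 2$, we put
\[
E_j:=(\rho_*f_*\omega_f^{\otimes j})^G .
\]
This is a vector bundle of rank $(2j-1)(g-1)$ on $B$ with $\rho^*E_j\subset f_*\omega_f^{\otimes j}$, and there is a multiplication map $\Sym^2E_2\to E_4$.

For $p\in B$, choose $p'\in\rho^{-1}(p)$ and let $C_p$ be the fiber of $f$ over $p'$. The stabilizer of $p'$ is cyclic, say of order $e$. We choose its generator $\sigma$ and a local parameter $t$ at $p'$ so that $\sigma^*t=\exp(2\pi\sqrt{-1}/e)\,t$. Let $\varphi_p$ be the automorphism of $C_p$ induced by $\sigma$. We call $p$ \emph{special} if $C_p$ is singular or $\varphi_p\ne\mathrm{id}$, and we write $\Sigma$ for the finite set of special points. If $h$ is the genus of $B$, we put
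\[
\chi:=2h-2+\#\Sigma .
\]
The degrees of $\psi^*\lambda$, $\psi^*\delta$ and $\psi^*\kappa$ are denoted by $\lambda_B$, $\delta_B$ and $\kappa_B$.
\end{definition}

The bundles $E_j$ and the set $\Sigma$ do not change when $B'$ is replaced by a larger Galois cover of $B$, so they depend only on $\psi$. If $\psi(p)\in\Mo$, the fiber of $E_j$ at $p$ is $H^0(C_p,\omega_{C_p}^{\otimes j})$. We have $\kappa_B>0$ and $\delta_B\ge0$, hence $\lambda_B>0$.

The aim of this section is the following result.

\begin{theorem}\label{moving}
Let $g>200$ and let $B$ be a general member of a covering family of curves of genus $h$ on $\Mb$. Then the following hold.

\smallskip
\noindent
$(1)$ $\lambda_B+\kappa_B\le\chi$. In particular, $\chi>0$.

\smallskip
\noindent
$(2)$ There is a vector bundle $N$ of rank $n-1$ on $B$ with $\deg N\ge-51\chi$, together with injective homomorphisms of sheaves $N\to E_2$ and $\alpha\colon N\to\O_B^{\oplus(n-1)}$.

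\smallskip
\noindent
$(3)$ $\lambda_B\le3(h-1)$ and $\chi\le A(h-1)$, where $A$ is an absolute constant. In particular, $h\ge2$.
\end{theorem}

\begin{remark}\label{Farkasconst}
The set $\Sigma$, and the method of controlling it by ages and by the boundary class, appear in \cite{Far2}. Part (3) is proved there with explicit constants: inequality (3) of that paper reads $2h-2\ge\frac{19}{100}\lambda_B+\frac1{220}\#\Sigma$ for $g\ge140$, so that one can take $A=442$. We include a short proof of (3) without computing $A$. The homomorphism $\alpha$ is a logarithmic version of the dual of the characteristic map, which is also used in \cite{Ser}, \cite{Far2} and \cite{CLM}.
\end{remark}

\subsection{Proof of Theorem~\ref{moving} (1) and (2)}

\begin{proposition}\label{charmap}
Let $B$ be a general member of a covering family. Then there exist a stable model $f\colon X\to B'$, an exact sequence of vector bundles
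\[
0\to\O_B^{\oplus(n-1)}\to W\to\omega_B(\Sigma)\to0,
\]
and a $G$-equivariant injective homomorphism $f_*\omega_f^{\otimes2}\to\rho^*W$.
\end{proposition}

\begin{proof}
Let $\cB\to T$ be the family. There is a finite surjective morphism from a scheme to $\Ms$ (see for example \cite{Loo}). Take a component of its fiber product with $\cB$ over $\Mb$ which dominates $\cB$, and normalize it in a Galois closure. This gives a finite Galois cover $\rho\colon\cB'\to\cB$, with $\cB'$ normal, over which the pull-back of the universal family on $\Mo$ extends to a stable family. The extension is unique, so the Galois group acts on it.

Choose a reduced divisor $\cD\subset\cB$ containing the branch locus of $\rho$ and the complement of $\psi^{-1}(\Mo)$, and put $\cD':=\rho^{-1}(\cD)_{\mathrm{red}}$. The singular locus of $\cB'$ has codimension at least $2$ and so does not dominate $T$. After shrinking $T$, we may therefore assume that $\cB'$ is smooth over $T$ and that $\cD$ and $\cD'$ are \'etale over $T$. The differential of $\cB'\to\Ms$ gives an equivariant homomorphism
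\[
\cA_{\cB'}\to\Omega_{\cB'}(\log\cD')=\rho^*\Omega_{\cB}(\log\cD).
\]
It is injective on the fiber at a general point, since $\psi$ is dominant.

Let $B$ be a general fiber of $\cB\to T$. Let $B'$ be a connected component of $\rho^{-1}(B)$ and $G$ its stabilizer. By restriction, we obtain a stable model and an equivariant injection $f_*\omega_f^{\otimes2}\to\rho^*W_0$, where $W_0:=\Omega_{\cB}(\log\cD)|_B$. There is an exact sequence
\[
0\to V\otimes\O_B\to W_0\to\omega_B(D)\to0,
\]
where $V$ is the cotangent space of $T$ and $D:=\cD\cap B\supset\Sigma$.

Let $W_1\subset W_0$ be the inverse image of $\omega_B(\Sigma)$. We claim that $f_*\omega_f^{\otimes2}$ maps into $\rho^*W_1$. Take $p\in D\setminus\Sigma$. Since $C_p$ is smooth, the local sections of $\cA$ at $[C_p]$ are regular forms, and their pull-backs have residue zero at $p'$. Taking invariants, we see that $E_2\to W_0$ factors through $W_1$ near $p$. Since $\varphi_p=\mathrm{id}$, we have $f_*\omega_f^{\otimes2}=\rho^*E_2$ near $p'$. This proves the claim.

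The composition $E_2\to W_1\to\omega_B(\Sigma)$ is non-zero because $\psi|_B$ is not constant. At a general point of $B$, its kernel is thus identified with a subspace of $V$ of dimension $n-1$. Choose a linear map $V\to\C^{n-1}$ which is an isomorphism on this subspace. The push-out $W$ of $W_1$ along this map has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{moving} (1) and (2)]
Near $p'$, choose a basis $s_1,\dots,s_n$ of $f_*\omega_f^{\otimes2}$ with
\[
\sigma^*s_j=\exp(2\pi\sqrt{-1}\,a_j/e)\,s_j,\qquad 0\le a_j<e .
\]
Then $\age(\varphi_p)=\sum_ja_j/e$. The bundle $\rho^*W$ has an invariant local basis, so the image of $s_j$ in $\rho^*W$ is divisible by $t^{a_j}$. There are $|G|/e$ points over $p$. Taking determinants and dividing degrees by $|G|$, we get
\begin{equation}\label{agesum}
\lambda_B+\kappa_B+\sum_{p}\age(\varphi_p)\le\deg W=\chi .
\end{equation}
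This proves (1).

A local basis of $E_2$ at $p$ is given by the sections $s_j$ with $a_j=0$ and the sections $t^{e-a_j}s_j$ with $a_j\ne0$. Hence Lemma~\ref{aut}~(1) and \eqref{agesum} give
\[
\deg E_2\ge\lambda_B+\kappa_B-\sum_pr(\varphi_p)\ge-50\sum_p\age(\varphi_p)\ge-50\chi .
\]
Regard $E_2$ as a subsheaf of $W$ of full rank, and put $N:=E_2\cap\O_B^{\oplus(n-1)}$. Then $E_2/N$ is a non-zero subsheaf of $\omega_B(\Sigma)$. Thus $N$ has rank $n-1$ and $\deg N\ge\deg E_2-\chi\ge-51\chi$.
\end{proof}

\subsection{Proof of Theorem~\ref{moving} (3)}
We use the following results of \cite{HM} and \cite{EH}.

\smallskip
\noindent
(a) The canonical class of $\Mb$ is $13\lambda-2\delta-\delta_1$. Every pluricanonical form on the smooth locus of $\Mb$ extends to a resolution of singularities.

\smallskip
\noindent
(b) For $g\ge140$, there is an effective $\Q$-divisor of class $a\lambda-\delta_0-\sum_{i\ge1}b_i\delta_i$ with $a\le61/10$ and $b_i\ge3/2$. It is a multiple of a Brill--Noether or Gieseker--Petri divisor (see also \cite{Far2} Proposition~2.5).

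\begin{proof}[Proof of Theorem~\ref{moving} (3)]
By (a) and (b), for sufficiently divisible $m$ we can write $mK_{\Mb}\sim L+L'$, where $L$ is a general member of the base point free system $|\frac45m\lambda|$ and $L'$ is effective. Let $\pi\colon Y\to\Mb$ be a resolution. The pluricanonical form with divisor $L+L'$ is regular on $Y$, and it vanishes along the proper transform of $L$, which equals $\pi^*L$. Thus $K_Y-\frac45\pi^*\lambda$ is $\Q$-linearly equivalent to an effective divisor.

After shrinking $T$, the covering family lifts to $Y$. The normal sheaf of $B\to Y$ is then generically generated by global sections, so it has non-negative degree. Therefore
\[
2h-2\ge K_Y\cdot B\ge\tfrac45\lambda_B .
\]
This gives $\lambda_B\le3(h-1)$, and hence $\delta_B\le12\lambda_B\le36(h-1)$.

Next we count the special points. If $r(\varphi_p)\ge100$, then $\age(\varphi_p)\ge2$ by Lemma~\ref{aut}~(1). By \eqref{agesum}, there are at most $\chi/2$ such points.

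Let $p$ be a special point with $r(\varphi_p)<100$. Since $g>200$, Lemma~\ref{aut}~(2) shows that $C_p$ is singular. Moreover $\ord(\varphi_p)\le e_0$ by Lemma~\ref{aut}~(3). The subgroup of $\langle\sigma\rangle$ acting trivially on $C_p$ has order $e/\ord(\varphi_p)$, and the map from the germ $(B',p')$ to the universal deformation space of $C_p$ is invariant under this subgroup. So the pull-back of the boundary divisor has multiplicity at least $e/\ord(\varphi_p)$ at $p'$. It follows that $p$ contributes at least $1/e_0$ to $\delta_B$.

Altogether we have $\#\Sigma\le\chi/2+e_0\delta_B$, whence
\[
\chi\le4(h-1)+2e_0\delta_B\le(4+72e_0)(h-1).\qedhere
\]
\end{proof}

\section{Nefness theorem}

In this section, we assume $g>200$. Let $B$ be a general member of a covering family of curves of genus $h$ on $\Mb$, and let $N$ and $\alpha$ be as in Theorem~\ref{moving}.

\begin{theorem}[Nefness theorem]\label{nef}
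Put $b:=6000\chi/g$. Then the class $(1+b)(F_1+F_2)-\Delta$ is nef on $B\times B$.
\end{theorem}

Since $b\le6000A(h-1)/g$ by Theorem~\ref{moving}~(3) and $F_1+F_2$ is ample, this implies Theorem~\ref{Intronef}.

\subsection{Proof of Theorem~\ref{nef}}
Let $\Gamma$ be the normalization of an irreducible curve in $B\times B$ which is neither a fiber nor the diagonal. The two projections $q_1,q_2\colon\Gamma\to B$ are finite and distinct. Let $Z$ be the pull-back of the diagonal to $\Gamma$. It is an effective divisor, which we regard as a finite subscheme. We have
\[
d:=\deg q_1+\deg q_2=(F_1+F_2)\cdot\Gamma,\qquad\deg Z=\Delta\cdot\Gamma .
\]
The morphisms $q_1$ and $q_2$ restrict to the same morphism $q_Z\colon Z\to B$.

We first construct a large common subsheaf of $q_1^*N$ and $q_2^*N$ whose slopes are not too negative.

\begin{lemma}\label{common}
There are a vector bundle $\Lambda$ on $\Gamma$ and injective homomorphisms $\iota_i\colon\Lambda\to q_i^*N$ $(i=1,2)$ such that the following hold.

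\smallskip
\noindent
$(\mathrm{i})$ $\iota_1$ and $\iota_2$ induce the same homomorphism $\Lambda|_Z\to q_Z^*N$.

\smallskip
\noindent
$(\mathrm{ii})$ $\rank\Lambda\ge\frac{11}4g-4$.

\smallskip
\noindent
$(\mathrm{iii})$ $\mu_{\min}(\Lambda)\ge-204\,d\chi/g$.
\end{lemma}

\begin{proof}
Let $P$ be the kernel of the surjection
\[
q_1^*N\oplus q_2^*N\to q_Z^*N,\qquad(u_1,u_2)\mapsto u_1|_Z-u_2|_Z .
\]
Then $\deg P=d\deg N-(n-1)\deg Z$. Since $q_1^*\alpha$ and $q_2^*\alpha$ agree on $Z$, there is a homomorphism
\[
P\to\O_\Gamma(-Z)^{\oplus(n-1)},\qquad(u_1,u_2)\mapsto(q_1^*\alpha)(u_1)-(q_2^*\alpha)(u_2).
\]
Its image has rank $n-1$, and therefore has degree at most $-(n-1)\deg Z$. Hence its kernel $\Lambda_0$ has rank $n-1$ and satisfies
\[
\deg\Lambda_0\ge d\deg N\ge-51\,d\chi .
\]
The maps $q_i^*\alpha$ are injective, so both projections $\Lambda_0\to q_i^*N$ are injective. They satisfy (i) by the definition of $P$.

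As $\Lambda_0$ embeds into a trivial bundle, all its subsheaves have degree at most $0$. Let $\Lambda\subset\Lambda_0$ be the step of the Harder--Narasimhan filtration formed by the graded pieces of slope at least $-204\,d\chi/g$. Then
\[
-51\,d\chi\le\deg\Lambda_0\le\deg(\Lambda_0/\Lambda)\le-\frac{204\,d\chi}{g}\rank(\Lambda_0/\Lambda).
\]
Thus $\rank(\Lambda_0/\Lambda)\le g/4$, which gives (ii). Condition (iii) holds by construction.
\end{proof}

\begin{lemma}\label{subdeg}
Every subsheaf $S$ of $q_1^*E_4\oplus q_2^*E_4$ satisfies $\deg S\le6d\chi$.
\end{lemma}

\begin{proof}
Take a finite cover $\tau\colon\Gamma'\to\Gamma$ by a smooth curve such that each $q_i\circ\tau$ lifts to a morphism $q'_i\colon\Gamma'\to B'$. Then $\tau^*S$ is a subsheaf of the nef bundle $\bigoplus_i(q'_i)^*f_*\omega_f^{\otimes4}$, whose degree is $\deg(\tau)\,d(\lambda_B+6\kappa_B)$. Every quotient of a nef bundle has non-negative degree. Hence $\deg S\le d(\lambda_B+6\kappa_B)$, and the assertion follows from Theorem~\ref{moving}~(1).
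\end{proof}

\begin{proposition}\label{corresp}
We have $\deg Z\le bd$.
\end{proposition}

\begin{proof}
Put $R:=q_1^*E_4\oplus q_2^*E_4$. The maps $\iota_i$, the injection $N\to E_2$ and the multiplication $\Sym^2E_2\to E_4$ define a homomorphism
\[
\Phi\colon\Sym^2\Lambda\to R .
\]
Let $I$ be its image, $S$ the saturation of $I$ in $R$, and $\ell$ their common rank. We have $\ell\le\rank R<14g$.

Let $x\in\Gamma$ be a general point. Then $q_1(x)$ and $q_2(x)$ are distinct, and they lie in an open set of $B$ which $\psi$ maps injectively into $\Mo$. Thus the smooth curves $C_{q_1(x)}$ and $C_{q_2(x)}$ are not isomorphic. The fiber of $\Lambda$ at $x$ injects into the space of quadratic differentials of each of them, and its dimension is at least $\frac{11}4g-4\ge2g$. Corollary~\ref{twocurves} gives $\ell\ge3(\frac{11}4g-5)$, so that
\begin{equation}\label{excess}
\ell-7(g-1)\ge\tfrac54g-8\ge g .
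\end{equation}

We estimate the length of $S/I$ in two ways. By Lemma~\ref{common}~(i), the image of $I$ in $R|_Z=q_Z^*E_4\oplus q_Z^*E_4$ is contained in the diagonal. So it has length at most $7(g-1)\deg Z$. Since $S$ is a subbundle of $R$, the map $S|_Z\to R|_Z$ is injective. Therefore the same bound holds for the image of $I$ in $S|_Z$, while $S|_Z$ has length $\ell\deg Z$. By \eqref{excess}, we obtain
\[
\length(S/I)\ge g\deg Z .
\]

On the other hand, $I$ is a quotient of $\Sym^2\Lambda$. Lemma~\ref{common}~(iii) gives
\[
\deg I\ge2\ell\,\mu_{\min}(\Lambda)\ge-28g\cdot\frac{204\,d\chi}{g}=-5712\,d\chi .
\]
Together with Lemma~\ref{subdeg}, this yields
\[
\length(S/I)=\deg S-\deg I\le5718\,d\chi .
\]
Hence $\deg Z\le5718\,d\chi/g\le bd$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nef}]
The class $(1+b)(F_1+F_2)-\Delta$ has degree $b$ on each fiber and degree $2b+2h$ on the diagonal. On any other irreducible curve, its degree is $(1+b)d-\deg Z$, which is positive by Proposition~\ref{corresp}.
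\end{proof}

\subsection{Proof of Theorem~\ref{Introcov}}
Put $F:=F_1+F_2$. We have $F^2=F\cdot\Delta=2$ and $\Delta^2=2-2h$. Thus, for any real number $u$,
\begin{equation}\label{pairing}
(uF-\Delta)\cdot((1+b)F-\Delta)=2(u-1)b-2h .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Introcov}]
Assume that $g>200$. A nef class has non-negative self-intersection number. So Theorem~\ref{nef} and \eqref{pairing} with $u=1+b$ give $h\le b^2$. Since $b\le6000Ah/g$ and $h>0$, we conclude that
\[
h\ge\frac{g^2}{(6000A)^2}.
\]
For $24\le g\le200$, we have $\covgen(\Mb)\ge1$ by Theorem~\ref{HME}. These cases are covered as soon as $c\le200^{-2}$.
\end{proof}

\begin{remark}
With Farkas's value $A=442$ from Remark~\ref{Farkasconst}, Theorem~\ref{Introcov} holds with $c=10^{-13}$. We have made no attempt to optimize the constant, and the bound improves on that of \cite{Far2} only for large $g$.
\end{remark}

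\section{Connecting families of curves}

The goal of this section is the following theorem.

\begin{theorem}[Connecting genus]\label{conn}
There is an absolute constant $c>0$ with the following property. Let $g>200$ and let $B$ be a general member of a connecting family of curves of genus $h$ on $\Mb$. Then
\[
3(h-1)\ge\lambda_B\ge cg^{7/3}.
\]
\end{theorem}

Theorem~\ref{Introconn} follows, the cases $24\le g\le200$ being again covered by Theorem~\ref{HME} after decreasing $c$.

\subsection{Divisors singular along the diagonal}
Let $v:=\kappa^n$ be the top self-intersection number of $\kappa$ on $\Mb$. As in diophantine approximation on products (cf.\ \cite{Voj}), we construct an auxiliary divisor by comparing the number of sections with the number of conditions.

\begin{proposition}\label{aux}
Let $s$ be a positive rational number such that
\[
s\Bigl(2+\frac{s}{g-1}\Bigr)<v^{1/n}.
\]
Then for sufficiently large and divisible $m$, there is a non-zero section of $\O(m\kappa)\boxtimes\O(m\kappa)$ on $\Mb\times\Mb$ which vanishes to order at least $ms$ along the diagonal of $\Mo$.
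\end{proposition}

We need two lemmas. The first is a standard consequence of the method of Xiao \cite{Xia}. The second is an estimate of Le Potier--Simpson type (cf.\ \cite{HL} Section~3.3).

\begin{lemma}\label{maxslope}
Let $f\colon X\to D$ be a family of stable curves of genus $g$ over a smooth projective curve, with smooth general fiber. Then $\mu_{\max}(f_*\omega_f^{\otimes2})\le(\omega_f)^2/(g-1)$.
\end{lemma}

\begin{proof}
Let $E$ be the maximal destabilizing subsheaf of $f_*\omega_f^{\otimes2}$. Take a rational number $\nu$ less than the slope of $E$, and a point $p\in D$. For large and divisible $k$, the bundle $(\Sym^kE)(-k\nu p)$ is globally generated. Its multiplication map to $(f_*\omega_f^{\otimes2k})(-k\nu p)$ is non-zero. Hence $2\omega_f-\nu f^*p$ is $\Q$-linearly equivalent to an effective divisor. Intersecting with the nef class $\omega_f$, we get $2(\omega_f)^2\ge\nu(2g-2)$. Now let $\nu$ tend to the slope of $E$.
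\end{proof}

\begin{lemma}\label{count}
Fix $g$ and $s>0$, and put $w:=2+s/(g-1)$. Then, uniformly for $0\le j\le ms$, we have
\[
h^0\bigl(\Ms,\Sym^j\cA\otimes\O(2m\kappa)\bigr)\le\binom{j+n-1}{n-1}\Bigl(\frac{v\,(mw)^n}{n!}+O(m^{n-1})\Bigr)
\]
as $m\to\infty$.
\end{lemma}

\begin{proof}
Put $\cF:=\Sym^j\cA\otimes\O(2m\kappa)$. Fix $k$ such that $H:=k\kappa$ is very ample on $\Mb$, and take general members $H_1,\dots,H_{n-1}$ of $|H|$. Let $\cY_i\subset\Ms$ be the inverse image of $H_1\cap\dots\cap H_i$, with $\cY_0=\Ms$. By Bertini's theorem, each $\cY_i$ is smooth and irreducible, and $Y:=H_1\cap\dots\cap H_{n-1}$ is a smooth curve meeting $\Mo$. It satisfies $\kappa_Y=k^{n-1}v$. Filtering sections on $\cY_i$ by their order of vanishing along $\cY_{i+1}$ for $i=0,\dots,n-2$, we obtain
\[
h^0(\Ms,\cF)\le\sum_{a\ge0}\binom{a+n-2}{n-2}\,h^0\bigl(\cY_{n-1},\cF(-aH)\bigr).
\]

Take a stable model of $Y\to\Mb$, with Galois cover $\rho\colon Y'\to Y$ and group $G$. Let $\cF'_a$ be the pull-back of $\cF(-aH)$ to $Y'$. Then $H^0(\cY_{n-1},\cF(-aH))$ injects into the space of sections of the bundle $\cF_a:=(\rho_*\cF'_a)^G$ on $Y$. Since $\rho^*\cF_a\subset\cF'_a$, Lemma~\ref{maxslope} gives
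\[
\mu_{\max}(\cF_a)\le\frac{\mu_{\max}(\cF'_a)}{|G|}\le\Bigl(\frac{j}{g-1}+2m-ak\Bigr)\kappa_Y\le(mw-ak)\kappa_Y .
\]
It follows that
\begin{align*}
\frac{h^0(\Ms,\cF)}{\rank\cF}&\le\sum_{0\le a\le mw/k}\binom{a+n-2}{n-2}\bigl((mw-ak)k^{n-1}v+1\bigr)\\
&=\frac{v\,(mw)^n}{n!}+O(m^{n-1}).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{aux}]
Let $V_j$ be the space of sections of $\O(m\kappa)\boxtimes\O(m\kappa)$ which vanish to order at least $j$ along the diagonal of $\Mo$. Since $\kappa$ is ample, we have
\[
\dim V_0=\frac{v^2m^{2n}}{(n!)^2}+O(m^{2n-1}).
\]
Let $U\to\Ms$ be an \'etale chart. The scheme $U$ is smooth and the inverse image of $\Mo$ is dense in it. So the pull-back to $U\times U$ of an element of $V_j$ vanishes to order at least $j$ along the whole diagonal of $U$. Its term of order $j$ is a section of $\Sym^j\Omega_U\otimes\O(2m\kappa)$, and these sections are compatible with changes of charts. As $\Omega_{\Ms}\subset\cA$, we obtain an injection
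\[
V_j/V_{j+1}\hookrightarrow H^0\bigl(\Ms,\Sym^j\cA\otimes\O(2m\kappa)\bigr).
\]
Summing the estimates of Lemma~\ref{count} over $0\le j<ms$, we get
\[
\dim(V_0/V_{ms})\le\frac{v\,(sw)^nm^{2n}}{(n!)^2}+O(m^{2n-1}).
\]
By assumption $(sw)^n<v$. Hence $V_{ms}\ne0$ for large and divisible $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{conn}}
The Weil--Petersson volume of the moduli space equals $(2\pi^2)^nv/n!$. By Schumacher and Trapani \cite{ST}, there is a constant $c_0>0$ such that
\begin{equation}\label{WP}
v\ge c_0^{\,g}\,(3g-3)!\,(2g)!
\end{equation}
for all large $g$ (the precise asymptotics are due to Mirzakhani and Zograf \cite{MZ}). Since $v>0$, we may assume that \eqref{WP} holds for all $g$ after decreasing $c_0$.

\begin{proof}[Proof of Theorem~\ref{conn}]
By \eqref{WP} and Stirling's formula, we have $v^{1/n}\ge c_1g^{5/3}$ for an absolute constant $c_1>0$. Hence there is an absolute constant $c_2>0$ such that Proposition~\ref{aux} applies to some rational number $s\ge c_2g^{4/3}$. Fix a section as in that proposition.

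Since the family is connecting, the pull-back of this section to $B\times B$ is non-zero for a general member $B$. Its divisor is numerically equivalent to $m\kappa_BF$, where $F=F_1+F_2$, and it contains the diagonal with multiplicity at least $ms$. Thus $uF-\Delta$ is numerically equivalent to an effective $\Q$-divisor for $u:=\kappa_B/s$.

A connecting family is covering, so Theorems~\ref{moving} and \ref{nef} apply to $B$. In particular, the intersection number \eqref{pairing} is non-negative. Therefore
\[
\frac{\kappa_B}{s}=u\ge\frac hb\ge\frac{g}{6000A}.
\]
We conclude that
\[
12\lambda_B\ge\kappa_B\ge\frac{c_2}{6000A}\,g^{7/3}.
\]
The inequality $3(h-1)\ge\lambda_B$ is part of Theorem~\ref{moving}~(3).
\end{proof}

\appendix

\section{Automorphisms of stable curves}

Ages of automorphisms of stable curves are analyzed in \cite{HM} and in Section~3 of \cite{Far2}. We need a lower bound which is proportional to the number of non-trivial eigenvalues.

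\begin{lemma}\label{aut}
Let $\varphi$ be an automorphism of a stable curve $C$ of genus $g\ge3$. Then the following hold.

\smallskip
\noindent
$(1)$ $\age(\varphi)\ge r(\varphi)/50$.

\smallskip
\noindent
$(2)$ If $C$ is smooth and $\varphi\ne\mathrm{id}$, then $r(\varphi)\ge(g-1)/2$.

\smallskip
\noindent
$(3)$ If $r(\varphi)<100$, then $\ord(\varphi)\le e_0$, where $e_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $C_i$ be the components of the normalization of $C$. Let $\gamma_i$ be the genus of $C_i$, and $D_i\subset C_i$ the set of points over the nodes. Put $Q_i:=H^0(C_i,2K_{C_i}+D_i)$, a space of dimension $3\gamma_i-3+\#D_i$. Taking the coefficient of $(dz/z)^2$ at each node, we get an equivariant exact sequence
\[
0\to\bigoplus_iQ_i\to H^0(C,\omega_C^{\otimes2})\to\C^{\{\text{nodes}\}}\to0,
\]
in which the last term is a permutation representation. Thus $H^0(C,\omega_C^{\otimes2})$ is a direct sum of representations $Q$ of $\langle\varphi\rangle$, one for each orbit of components and one for each orbit of nodes.

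If a summand $Q$ satisfies
\begin{equation}\label{trace}
\operatorname{Re}\tr(\varphi^*|_Q)\le\tfrac23\dim Q,
\end{equation}
then $\sum(1-\cos2\pi x_j)\ge\frac13\dim Q$, where the sum is over the eigenvalues on $Q$. We have $1-\cos\theta\le\min\{\theta,2\}$ for $\theta\ge0$. Hence such a summand contributes at least $\dim Q/(6\pi)$ to $\age(\varphi)$, and at least $\dim Q/6$ to $r(\varphi)$.

For an orbit of length at least $2$, the trace is zero and \eqref{trace} holds. A fixed node, or a component on which $\varphi$ is the identity, gives a trivial representation.

It remains to consider a component $C_i$ on which $\varphi$ induces a non-trivial automorphism. By stability, $H^1(C_i,2K_{C_i}+D_i)=0$. The holomorphic Lefschetz formula then expresses the trace on $Q_i$ as a sum over the fixed points. Let $\varepsilon$ be the eigenvalue on the cotangent space at a fixed point. The corresponding term is $\varepsilon/(1-\varepsilon)$ if the point lies in $D_i$, and $\varepsilon^2/(1-\varepsilon)$ otherwise. The real parts of these numbers are $-1/2$ and $-1/2-\operatorname{Re}\varepsilon$, so both are at most $1/2$. There are at most $2\gamma_i+2$ fixed points, and therefore
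\[
\operatorname{Re}\tr(\varphi^*|_{Q_i})\le\gamma_i+1\le\tfrac13\dim Q_i+2 .
\]
Thus \eqref{trace} holds if $\dim Q_i\ge6$. In particular, this proves (2).

If $\dim Q_i\le5$, then either $\gamma_i=2$, or $\gamma_i=1$ and $1\le\#D_i\le5$, or $\gamma_i=0$ and $3\le\#D_i\le8$. In each case, an automorphism of $C_i$ preserving $D_i$ has order at most $10$. So either $\varphi$ acts trivially on $Q_i$, or $Q_i$ contributes at least $1/10\ge\dim Q_i/50$ to the age. We have shown that every non-trivial summand $Q$ contributes at least $\dim Q/50$ to the age, which proves (1).

Finally, assume that $r(\varphi)<100$. An orbit of nodes of length $k$ contributes $k-1$ to $r(\varphi)$, so $k\le100$. Hence $\varphi':=\varphi^{2\cdot100!}$ preserves every $C_i$ and fixes every point of every $D_i$. Moreover $r(\varphi')\le r(\varphi)<100$. Applying the above estimate to $\varphi'$, we see that $\varphi'$ is the identity on every $C_i$ with $\dim Q_i\ge600$. For the remaining components, the pair $(\gamma_i,\#D_i)$ belongs to a fixed finite set, so the stable pointed curves $(C_i,D_i)$ have automorphism groups of bounded order. This proves (3).
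\end{proof}

\section{Quadrics containing two curves}

The following is Castelnuovo's argument (cf.\ \cite{ACGH} Chapter~III), applied to a curve with two components.

\begin{lemma}\label{cast}
Let $Y_1$ and $Y_2$ be distinct irreducible non-degenerate curves in $\PP^k$, where $k\ge3$. Then the reduced curve $Y:=Y_1\cup Y_2$ imposes at least $3k$ independent conditions on quadrics.
\end{lemma}

\begin{proof}
Let $U$ be the variety of hyperplanes which meet $Y$ in $\deg Y$ distinct points. For $H\in U$, the monodromy group $M$ is a subgroup of $\mathfrak S_1\times\mathfrak S_2$, where $\mathfrak S_i$ is the symmetric group of $Y_i\cap H$. By the uniform position theorem (\cite{ACGH} Chapter~III, Section~1), $M$ surjects onto each factor.

The dual variety of $Y_1$ is an irreducible hypersurface. By biduality, it is neither the dual variety of $Y_2$ nor a hyperplane. So a general hyperplane tangent to $Y_1$ meets $Y_2$ transversally, at smooth points not on $Y_1$. Moreover, it is simply tangent to $Y_1$ at one point and transversal to $Y_1$ elsewhere. A small loop around it gives an element $(\tau,1)\in M$, where $\tau$ is a transposition. Taking conjugates, we get $\mathfrak S_1\times1\subset M$. By symmetry, $M=\mathfrak S_1\times\mathfrak S_2$.

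Let $k=k_1+k_2$ with $k_1,k_2\ge0$. By what we have shown, the covering of $U$ which parametrizes the choices of $k_1$ points of $Y_1\cap H$ and $k_2$ points of $Y_2\cap H$ is irreducible. For general $H$, each set $Y_i\cap H$ spans $H$, so at least one such choice is linearly independent. By irreducibility, every such choice is linearly independent for general $H$. Thus $Y\cap H$ is in linearly general position in $H\cong\PP^{k-1}$.

Since $\deg Y_i\ge k$, we can choose $2k-1$ points of $Y\cap H$. For any one of them, divide the others into two sets of $k-1$ points. The spans of these two sets form a quadric in $H$ which misses the given point. Hence $Y\cap H$ imposes at least $2k-1$ conditions on quadrics. In the homogeneous coordinate ring of $Y$, the kernel of the restriction to $Y\cap H$ in degree $2$ contains the multiples of the equation of $H$, which form a space of dimension $k+1$. The degree $2$ part of this ring therefore has dimension at least $(2k-1)+(k+1)=3k$.
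\end{proof}

\begin{corollary}\label{twocurves}
Let $C_1$ and $C_2$ be non-isomorphic smooth projective curves of genus $g\ge2$. Let $L$ be a vector space of dimension at least $2g$, with injective linear maps $L\to H^0(C_i,2K_{C_i})$ for $i=1,2$. Then the multiplication map
\[
\Sym^2L\to H^0(C_1,4K_{C_1})\oplus H^0(C_2,4K_{C_2})
\]
has rank at least $3(\dim L-1)$.
\end{corollary}

\begin{proof}
Put $k:=\dim L-1\ge2g-1$. After removing base points, $L$ defines morphisms from $C_1$ and $C_2$ to the same projective space $\PP^k$. Their images $Y_1$ and $Y_2$ are non-degenerate, hence of degree at least $k$. Since $4g-4<2k$, each map $C_i\to Y_i$ is birational. In particular $Y_1\ne Y_2$. The kernel of the multiplication map is the space of quadrics containing $Y_1\cup Y_2$, so the assertion follows from Lemma~\ref{cast}.
\end{proof}

\end{document}
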